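\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathrm{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title{Metric Spaces with a Logarithmic Competitive Ratio:\\
A Dichotomy for Task Systems and Servers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The randomized competitive ratio of \emph{metrical task systems} was long
conjectured to be $\Theta(\log n)$ in every $n$-point metric space. The
conjecture is false, and we determine where it is true. It holds on the finite
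subspaces of a metric space if and only if that space is bi-Lipschitz equivalent
to a \emph{snowflake}, that is, to a metric raised to a power less than one. Every
other space has $n$-point subspaces with ratio at least $(\log n)^{3/2-o(1)}$.
The main step is an $O(\log n)$-competitive algorithm for the $K$-server problem
on every $n$-point snowflake, for every $K$. The algorithm uses no embedding into
trees. It draws one random Lipschitz function and follows the minimizer of the
work function perturbed by it.
\end{abstract}

\section{Introduction}

This paper studies how the geometry of a metric space determines the power of
randomization in two online problems, metrical task systems and the $K$-server
problem.

In a \textsl{metrical task system} (MTS), a model due to Borodin, Linial, and
Saks~\cite{BLS92}, an algorithm occupies one of the $n$ points of a metric space.
Each task puts a cost on every point. The algorithm sees the task, moves, and pays
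the distance it moved plus the cost at its new position.

In the \textsl{$K$-server problem} of Manasse, McGeoch, and Sleator~\cite{MMS90},
the algorithm has $K$ servers in a metric space. Each request is a point to which
some server must be brought, and the cost is the total movement. In both problems
the expected cost of an online algorithm is compared with the offline optimum.

The deterministic competitive ratios do not depend on the geometry. They are
$2n-1$ for MTS~\cite{BLS92} and, by recent work, $K$ for
servers~\cite{MMS90,CKZ26}. For three decades the randomized ratios were expected
to behave in the same way, and to be $\Theta(\log n)$ and $\Theta(\log K)$ in all
spaces. Bartal, Bollob\'as, and Mendel~\cite{BBM06} used Ramsey-type theorems to
prove the lower bound $\Omega(\log n/\log^2\log n)$ in every space. It was improved
in~\cite{BLMN05}, and then to $\Omega(\log n)$ by Bubeck, Coester, and
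Rabani~\cite{BCR23}. The latter paper also refuted the conjectured upper bounds.
It constructs spaces in which the ratios are $\Omega(\log^2 n)$ and
$\Omega(\log^2K)$. The first bound is matched in~\cite{BCLL21}, and the second in
the recent preprint~\cite{OAI26}. Thus the ratio of MTS ranges from $\log n$ to
$\log^2n$, and it is natural to ask for which spaces the conjecture was right. It
is known to be right for hierarchically well-separated trees
(HSTs)~\cite{BCLL21}, and hence for spaces that are probabilistically
approximated by HSTs within a constant factor.

We answer this question for all classes of metric spaces that are closed under
taking subspaces. A \emph{snowflake} is a metric of the form $d^{1-\e}$, where $d$
is an arbitrary metric and $\e>0$. We prove that the ratio of MTS is
$\Theta(\log n)$ throughout a class if and only if its members are uniformly
bi-Lipschitz equivalent to snowflakes with a common $\e$. There is also a gap:
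when the ratio is not $O(\log n)$, it is at least $(\log n)^{3/2-o(1)}$. In
particular, every counterexample to the conjecture disappears when its distances
are raised to the power $0.99$.

The upper bound is our main contribution, and we prove it for the $K$-server
problem with any number of servers. On an $n$-point space with the metric
$d^{1-\e}$ we obtain the ratio $O(\e^{-1}\log n)$. For fixed $\e$ and $n$
polynomial in $K$, this is the conjectured $\Theta(\log K)$. By comparison, the
bound of~\cite{BCLLM18} for HSTs, which are very special snowflakes, and the
general bound of~\cite{OAI26} are both $O(\log^2K)$. We do not obtain a bound in
terms of $K$ alone.

The usual route to a randomized algorithm is probabilistic approximation by
HSTs~\cite{Bar96,FRT04}. It cannot give our bound. If $d$ is the metric of a
bounded degree expander, the argument of~\cite{LLR95} shows that this step alone
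loses a factor $\Omega(\log^{1-\e}n)$ on $d^{1-\e}$. Our algorithm works in the
given space. Before the first request it draws a random $1$-Lipschitz function
$g$, which we regard as a price for each point. At all times it occupies a
configuration that minimizes the work function plus the prices of the occupied
points. The increase of this minimum at a request is a function of $g$. Its
gradient identifies the server that moved, and its sum over all requests is
essentially the offline optimum. An integration by parts then bounds the movement.
What remains is a static problem, that of choosing the distribution of $g$.

\subsection{Related Work}

Following a randomly perturbed leader is a standard method of online
learning~\cite{KV05}. Minimizers of a work function with an added linear term,
and the quasiconvexity property on which we rely, come from Koutsoupias and
Papadimitriou~\cite{KP95}. Averaging such minimizers over a dual ball and
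integrating by parts is the Steiner point method for chasing convex
bodies~\cite{BKLLS20,Sel20}. On the uniform space, our algorithm is closely
related to the paging algorithms of~\cite{ACN00,BMN15}.

The construction of the prices borrows from the theory of metric embeddings. We
use competing exponential shifts as in~\cite{MPX13}, rates governed by the local
growth of balls as in~\cite{FRT04,ABN11}, and coordinates indexed by volume
instead of by scale as in~\cite{KLMN05}. For MTS, probabilistic approximation has
been avoided before, by multi-embeddings~\cite{BM04} and by multiscale
regularization~\cite{EL22}. Those methods may well give another proof of our upper
bound in the case of MTS, but we do not know how to apply them to $K$ servers.

The geometric step, that a space without long approximate paths is equivalent to
a snowflake, is a quantitative form of a theorem of Laakso presented by Tyson and
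Wu~\cite{TW05}. The lower bound is obtained by mapping the basic construction
of~\cite{BCR23} to the real line. Christianson~\cite{Chr26} has mapped that
construction to normed spaces of high dimension, for convex body chasing.

\paragraph{Outline of the paper.}
Section~\ref{sec:overview} gives the definitions and reduces the dichotomy to
three theorems. Section~\ref{sec:ramsey} proves the geometric one.
Section~\ref{sec:alg} analyzes the algorithm for general prices, and
Section~\ref{sec:prices} constructs prices on snowflakes.
Section~\ref{sec:lower} proves the lower bound. Section~\ref{sec:open} lists open
problems.

\section{Overview and Definitions}\label{sec:overview}

Throughout, $D$ is the metric in which movement is charged.

\begin{definition}
Let $(M,D)$ be a metric space with $n\ge2$ points. In the \emph{MTS problem} on
$M$, a task is a function $c:M\to[0,\infty]$. An algorithm at $x$ serves it by
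choosing a point $y$, at cost $D(x,y)+c(y)$. In the \emph{$K$-server problem} on
$M$, where $K<n$, a request is a point of $M$, and it is served by moving one of
$K$ servers to it, at a cost equal to the distance moved.

A randomized online algorithm is \emph{$\rho$-competitive} if, on every input
fixed in advance, its expected cost is at most $\rho\cdot\opt+c_0$. Here $\opt$ is
the optimal offline cost, and $c_0$ does not depend on the input. The \emph{ratio}
of a problem is the infimum of such $\rho$.
\end{definition}

\begin{definition}
A metric $D$ \emph{$\alpha$-approximates} a metric $D'$ on the same set if
$D'\le D\le\alpha D'$. For $0\le\e\le1/2$, an \emph{$\e$-snowflake} is a metric of
the form $d^{1-\e}$, where $d$ is a metric.
\end{definition}

Every metric is a $0$-snowflake, and every ultrametric is a $\frac12$-snowflake.
Larger $\e$ would give nothing new, since a smaller positive power of a metric is
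again a metric. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\F$ be a class of metric spaces, finite or infinite.
\begin{enumerate}
\item Suppose there are $\alpha\ge1$ and $\e>0$ such that every member of $\F$
$\alpha$-approximates an $\e$-snowflake. Then on every $n$-point subspace of a
member of $\F$, the ratio of MTS is $\Theta(\log n)$, and the ratio of the
$K$-server problem is $O(\log n)$ for every $K$. The constants depend only on
$\alpha$ and $\e$.
\item Otherwise, for every large $n$, some member of $\F$ has an $n$-point
subspace on which the ratios of MTS and of the $(n-1)$-server problem are
$\Omega\bigl((\log n)^{3/2}/(\log\log n)^{7/2}\bigr)$.
\end{enumerate}
\end{theorem}

Ratios are unchanged by scaling the metric, and they change by a factor of at most
$\alpha$ under $\alpha$-approximation. We also use two known results.

\begin{proposition}\label{prop:known}
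Let $M$ be an $n$-point metric space.
\begin{enumerate}
\item \textup{(\cite{BBM06})} If the $(n-1)$-server problem on $M$ has a
$\rho$-competitive randomized algorithm, then MTS on $M$ has a
$(2\rho+1)$-competitive one.
\item \textup{(\cite{BCR23})} The ratio of MTS on $M$ is $\Omega(\log n)$, and
that of the $K$-server problem is $\Omega(\log K)$.
\end{enumerate}
\end{proposition}

The two cases of Theorem~\ref{thm:main} are distinguished by one family of
subspaces.

\begin{definition}
An \emph{$\ell$-path} in $(M,D)$ is a sequence $y_0,\dots,y_\ell$ such that, for
some $u>0$ and all $i,j$, we have $u|i-j|\le D(y_i,y_j)\le2u|i-j|$.
\end{definition}

\begin{theorem}\label{thm:ramsey}
Let $\ell\ge2$. A metric space with no $\ell$-path $40\ell$-approximates an
$\e$-snowflake, where $\e=\Theta(1/(\ell\log\ell))$ depends only on $\ell$.
\end{theorem}

It remains to show that snowflakes are easy and that paths are hard.

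\begin{theorem}\label{thm:upper}
For every $0\le\e\le1/2$, every $n$-point $\e$-snowflake, and every $K<n$, the
ratio of the $K$-server problem is $O(\min\{1/\e,\log n\}\cdot\log n)$.
\end{theorem}

The case $\e=0$ gives a short proof of the bound $O(\log^2n)$ in all metric
spaces, which is also implied by~\cite{OAI26}. The factor $1/\e$ cannot be
replaced by $o(1/\e)$. Indeed, the hard spaces of~\cite{BCR23} have aspect ratio
polynomial in $n$, so they $O(1)$-approximate $\e$-snowflakes with $\e=1/\log n$.

\begin{theorem}\label{thm:lower}
The ratio of MTS on $n$ equally spaced points of the line is
$\Omega\bigl((\log n)^{3/2}/(\log\log n)^{7/2}\bigr)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}.]
A subspace of an $\e$-snowflake is an $\e$-snowflake, so the first case follows
from Theorem~\ref{thm:upper} and Proposition~\ref{prop:known}. In the second case,
Theorem~\ref{thm:ramsey} shows that for every $n\ge3$ some member of $\F$ contains
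an $(n-1)$-path. Apply Theorem~\ref{thm:lower} and the first part of
Proposition~\ref{prop:known} to this path.
\end{proof}

The same theorems give a bound for each individual space.

\begin{corollary}\label{cor:finite}
On an $n$-point space with no $\ell$-path, $\ell\ge2$, the ratios of MTS and of
the $K$-server problem are $O(\ell^2\log\ell\cdot\log n)$.
\end{corollary}

\section{A Ramsey-type Theorem for Paths and Snowflakes}\label{sec:ramsey}

Let $(M,D)$ have no $\ell$-path, and put $\delta=1/(10\ell)$. A \emph{chain} is a
finite sequence of points $x_0,\dots,x_q$. Its \emph{steps} are the numbers
$D(x_{i-1},x_i)$, and its \emph{length} is their sum.

\begin{lemma}\label{lem:detour}
If $D(x_0,x_q)=1$ and all steps are at most $\delta$, then the length of the chain
exceeds $1+\delta$.
\end{lemma}
\begin{proof}
Suppose not, and let $a_i$ be the length of $x_0,\dots,x_i$. For $i\le j$ the
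triangle inequality gives $1\le a_i+D(x_i,x_j)+a_q-a_j$. Therefore
\[ a_j-a_i-\delta\le D(x_i,x_j)\le a_j-a_i . \]
For $0\le u\le\ell$, let $y_u$ be the first $x_i$ with $a_i\ge u/\ell$. For this
index, $a_i\le u/\ell+\delta$. So for $u\ne v$ the distance $D(y_u,y_v)$ lies
between $|u-v|/\ell-2\delta$ and $|u-v|/\ell+\delta$, and hence between
$0.8|u-v|/\ell$ and $1.1|u-v|/\ell$. This is an $\ell$-path, a contradiction.
\end{proof}

Define $p\in(1,2)$ by $(\delta/4)^{p-1}(1+\delta/2)=1$. Then
$p-1=\Theta(1/(\ell\log\ell))$.

\begin{lemma}\label{lem:chain}
Every chain satisfies
$\sum_{i=1}^qD(x_{i-1},x_i)^p\ge(\delta/4)^pD(x_0,x_q)^p$.
\end{lemma}
\begin{proof}
We use induction on $q$. We may assume $x_0\ne x_q$ and scale so that
$D(x_0,x_q)=1$. The claim is clear if some step is at least $\delta/4$, which
includes the case $q=1$.

Otherwise mark $x_0$, and repeatedly mark the first later point whose distance
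from the last marked point is at least $\delta/4$. The distances
$b_1,\dots,b_h$ between consecutive marked points lie in $[\delta/4,\delta/2)$,
and the last marked point is within $\delta/4$ of $x_q$. Lemma~\ref{lem:detour},
applied to the marked points followed by $x_q$, gives
$\sum_jb_j\ge1+\delta/2$. Hence
$\sum_jb_j^p\ge(\delta/4)^{p-1}\sum_jb_j\ge1$. The subchain between two
consecutive marked points has fewer than $q$ steps, because $b_j<1$. Summing the
induction hypothesis over these subchains proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ramsey}.]
Let $d(x,y)$ be the infimum of $\sum_iD(x_{i-1},x_i)^p$ over all chains from $x$
to $y$. It is symmetric and satisfies the triangle inequality. By
Lemma~\ref{lem:chain}, $(\delta/4)^pD^p\le d\le D^p$. So $d$ is a metric and
$d^{1/p}\le D\le40\ell\,d^{1/p}$. Take $\e=1-1/p$.
\end{proof}

\section{The Perturbed Work Function Algorithm}\label{sec:alg}

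In this section $(M,D)$ is any finite metric space. A \emph{configuration} is a
set of $K$ points, and $X-x+y$ denotes $(X\setminus\{x\})\cup\{y\}$. We may assume
that the servers start at distinct points, since this affects only the additive
constant. Fix requests $r_1,\dots,r_T$. The \emph{work function} $w_t(X)$ is the
least cost of serving $r_1,\dots,r_t$ and ending in $X$. Thus
$\opt=\min_Xw_T(X)$. We need the following facts from~\cite{KP95}. The second is
the case of a single exchange in the quasiconvexity lemma of that paper.

\begin{itemize}
\item[(W1)] We have $w_t(X)\ge w_{t-1}(X)$, with equality if $r_t\in X$. If
$r_t\notin X$, then $w_t(X)=w_{t-1}(X-x+r_t)+D(x,r_t)$ for some $x\in X$.
\item[(W2)] For all configurations $A,B$ and every $a\in A\setminus B$, there is
$b\in B\setminus A$ such that
\[ w_t(A-a+b)+w_t(B-b+a)\le w_t(A)+w_t(B). \]
\end{itemize}

\begin{definition}
A \emph{price system} consists of a finite set $I$, a \emph{rate} $\lambda_a>0$
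for each $a\in I$, and a function $g_x:[0,1]^I\to\R$ for each $x\in M$, with the
following properties.
\begin{itemize}
\item[(P1)] Each $g_x$ is a maximum of finitely many affine functions, each of
which is nondecreasing in every coordinate.
\item[(P2)] $|g_x(\xi)-g_y(\xi)|\le D(x,y)$ for all $x,y\in M$ and all
$\xi\in[0,1]^I$.
\end{itemize}
The vector $\xi$ is drawn with independent coordinates, where $\xi_a$ has density
\[ f_a(u)=\frac{\lambda_ae^{-\lambda_au}}{1-e^{-\lambda_a}},\qquad 0\le u\le1 . \]
Write $\partial_a$ for the derivative in $\xi_a$. For almost every $\xi$ we can
define
\[ V(x)=\{a\in I:\partial_ag_x(\xi)>0\},\qquad
\Delta(x,y)=\sum_{a\notin V(y)}\partial_ag_x(\xi). \]
The \emph{width} of the system is
\[ R=\sum_{a\in I}f_a(1)+\operatorname*{ess\,sup}_{\xi}\ \max_{x\in M}
\sum_{a\in V(x)}\lambda_a . \]
\end{definition}

So $\Delta(x,y)$ measures how strongly the price of $x$ depends on the variables
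that do not affect the price of $y$. Let
\[ W_t(X)=w_t(X)+\sum_{x\in X}g_x(\xi). \]
The algorithm draws $\xi$ once, and at time $t$ it occupies a minimizer $X_t$ of
$W_t$. Reaching $X_0$ costs only a constant. The next lemma shows that the
algorithm can serve each request by moving at most one server.

\begin{lemma}\label{lem:swap}
Let $B$ minimize $W_{t-1}$. If $r_t\in B$, then $B$ minimizes $W_t$. Otherwise
$B-x+r_t$ minimizes $W_t$ for some $x\in B$.
\end{lemma}
\begin{proof}
Write $r=r_t$. The first claim is immediate from (W1). If $r\notin X$, then (W1)
and (P2) give $x\in X$ with $W_t(X)\ge W_t(X-x+r)$. So $W_t$ has a minimizer $A$
that contains $r$. Suppose $r\notin B$. Adding prices preserves (W2), so there is
$x\in B\setminus A$ with
\[ W_{t-1}(A-r+x)+W_{t-1}(B-x+r)\le W_{t-1}(A)+W_{t-1}(B). \]
The first term is at least $W_{t-1}(B)$, and hence
$W_{t-1}(B-x+r)\le W_{t-1}(A)$. Both of these configurations contain $r$, so the
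same inequality holds for $W_t$.
\end{proof}

Break ties by a fixed rule. Let $x_t$ be the point from which a server moves to
$r_t$, with $x_t=r_t$ if no server moves. The cost of the algorithm is
$\sum_tD(x_t,r_t)$. For any function $h:M\to\R$,
\begin{equation}\label{eq:tele}
\sum_{t=1}^T\bigl(h(r_t)-h(x_t)\bigr)=\sum_{x\in X_T}h(x)-\sum_{x\in X_0}h(x),
\end{equation}
which is at most $2K\max|h|$ in absolute value.

\begin{lemma}[Perturbation Lemma]\label{lem:perturb}
There is a constant $c_0$, independent of the requests, such that
\[ \E\sum_{t=1}^T\Delta(x_t,r_t)\le R\cdot\opt+c_0 . \]
\end{lemma}
\begin{proof}
Let $\mu_t(\xi)=\min_XW_t(X)$ and $G_t=\mu_t-\mu_{t-1}$. These are continuous
piecewise affine functions of $\xi$. By (W1) and (P2), for \emph{every}
$\xi\in[0,1]^I$,
\begin{equation}\label{eq:G}
G_t(\xi)\ge0,\qquad \sum_{t=1}^TG_t(\xi)\le\opt+K\operatorname{diam}(M).
\end{equation}

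Almost every $\xi$ is an interior point at which all the $\mu_t$ and all the $g_x$
are differentiable. Fix such a $\xi$ and the corresponding $X_t$. The function
$\xi'\mapsto w_t(X_t)+\sum_{x\in X_t}g_x(\xi')-\mu_t(\xi')$ is nonnegative and
vanishes at $\xi$. Therefore $\nabla\mu_t=\sum_{x\in X_t}\nabla g_x$ at $\xi$, and
\[ \nabla G_t=\nabla g_{r_t}-\nabla g_{x_t}. \]
Put $h(x)=\sum_{a\in I}\partial_ag_x(\xi)$. Since $\partial_ag_{r_t}=0$ for
$a\notin V(r_t)$, we get
\begin{equation}\label{eq:grad}
\sum_{a\in V(r_t)}\partial_aG_t=h(r_t)-h(x_t)+\Delta(x_t,r_t).
\end{equation}

Now fix $a$, $t$, and all coordinates other than $u=\xi_a$. By (P1), $g_{r_t}$ is
a convex nondecreasing function of $u$. So, up to finitely many points, the set of
$u$ for which $a\in V(r_t)$ is an interval $(u_0,1]$, possibly empty. Since
$f_a'=-\lambda_af_a$, integration by parts gives
\[ \int_{u_0}^1G_t'(u)f_a(u)\,du
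=G_t(1)f_a(1)-G_t(u_0)f_a(u_0)+\lambda_a\int_{u_0}^1G_t(u)f_a(u)\,du . \]
We drop the term $-G_t(u_0)f_a(u_0)\le0$ and average over the other coordinates.
Writing $\xi^{a}$ for $\xi$ with its coordinate $a$ replaced by $1$, we obtain
\[ \E\bigl[\one_{a\in V(r_t)}\,\partial_aG_t\bigr]
\le f_a(1)\,\E\bigl[G_t(\xi^a)\bigr]
+\E\bigl[\lambda_a\one_{a\in V(r_t)}\,G_t(\xi)\bigr]. \]
Sum this over $a$ and $t$, and apply \eqref{eq:G} at $\xi$ and at each $\xi^a$.
The right side is then at most $R\,(\opt+K\operatorname{diam}(M))$. By
\eqref{eq:grad} and \eqref{eq:tele}, the left side differs from
$\E\sum_t\Delta(x_t,r_t)$ by at most a constant, because $h$ is bounded uniformly
in $\xi$.
\end{proof}

\begin{corollary}\label{cor:ratio}
Suppose that for almost every $\xi$ there is a function $H:M\to\R$, bounded
uniformly in $\xi$, such that
\[ D(x,y)\le\beta\,\Delta(x,y)+H(y)-H(x)\qquad\text{for all }x,y\in M. \]
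Then the algorithm is $\beta R$-competitive, for every $K$.
\end{corollary}
\begin{proof}
Sum over the pairs $(x_t,r_t)$, and use \eqref{eq:tele} and
Lemma~\ref{lem:perturb}.
\end{proof}

For example, on the uniform space take $I=M$, $g_x=\xi_x$, and all rates equal to
$2\ln n$. Then $\Delta=D$ and $R\le2\ln n+1$. Here, and again below, we use
\begin{equation}\label{eq:boundary}
f_a(1)=\frac{\lambda_a}{e^{\lambda_a}-1}\le e^{-\lambda_a/2}.
\end{equation}

\section{Price Systems on Snowflakes}\label{sec:prices}

In this section we prove Theorem~\ref{thm:upper}. Let $D=d^{\theta}$, where
$\theta=1-\e\in[\frac12,1]$. All balls are closed balls of the metric $d$, and
$N(x,u)$ is the number of points in the ball $B(x,u)$. A \emph{scale} is an
integer power of two.

At each scale we cover part of the space by clusters, and put a tent of random
height over each cluster. To keep the width small, clusters that are far apart, in
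location or in scale, will share their random variables.

\begin{definition}
A point $x$ is \emph{light} at scale $s$ if $2N(x,3s)\le N(x,23s)$.
\end{definition}

Only finitely many scales have light points. At each such scale $s$ we partition
the light points greedily. Among the light points not yet covered, choose $z$ with
the largest $N(z,2s)$, and let $Q$ be the set of uncovered light points in
$B(z,4s)$. Declare $Q$ covered, and repeat. Each triple $(s,z,Q)$ obtained in this
way is called a \emph{site}, and is denoted
$\sigma=(s_\sigma,z_\sigma,Q_\sigma)$. Let $c=2^{18}$, and put
\[ m_\sigma=N(z_\sigma,2s_\sigma),\qquad n_\sigma=N(z_\sigma,3cs_\sigma). \]
The \emph{core} of $\sigma$ is $B(z_\sigma,2s_\sigma)$, and its \emph{class} is
$t_\sigma=\lfloor\log_2n_\sigma\rfloor$. We say that $\sigma$ \emph{reaches} $x$
if $d(x,Q_\sigma)<s_\sigma$. In that case $d(x,z_\sigma)<5s_\sigma$.

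Define the growth at $x$ by
\[ \gamma_s(x)=\log_2\frac{N(x,2^{20}s)}{N(x,s)} . \]
The sum over all scales telescopes:
\begin{equation}\label{eq:growth}
\sum_s\gamma_s(x)=20\log_2n .
\end{equation}

\begin{lemma}\label{lem:reach}
If a site $\sigma$ of scale $s$ reaches $x$, then
$1\le\log_2(n_\sigma/m_\sigma)\le\gamma_s(x)$. In particular, each point is
reached at no more than $20\log_2n$ scales.
\end{lemma}
\begin{proof}
The first inequality holds because $z_\sigma$ is light. Choose $y\in Q_\sigma$
with $d(x,y)<s$. By the choice of $z_\sigma$, we have
$N(x,s)\le N(y,2s)\le m_\sigma$. Also
$n_\sigma\le N(x,(3c+5)s)\le N(x,2^{20}s)$. The last claim follows from
\eqref{eq:growth}.
\end{proof}

\begin{lemma}\label{lem:overlap}
A point lies in the cores of at most $20$ sites of any one class.
\end{lemma}
\begin{proof}
Centers of scale $s$ are more than $4s$ apart, so cores of the same scale are
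disjoint. Suppose that the cores of $\sigma$ and $\sigma'$ meet, and that
$s_\sigma\ge2^{20}s_{\sigma'}$. Since $3c+2\le2^{20}$, the ball
$B(z_{\sigma'},3cs_{\sigma'})$ is contained in $B(z_\sigma,3s_\sigma)$. As
$z_\sigma$ is light, $n_{\sigma'}\le n_\sigma/2$, and the two classes differ.
\end{proof}

Two distinct sites $\sigma,\sigma'$ \emph{conflict} if they have the same class
and
\[ d(z_\sigma,z_{\sigma'})\le c\max\{s_\sigma,s_{\sigma'}\}. \]
Scan the sites of all scales in nonincreasing order of $m_\sigma$. Give $\sigma$
the least positive integer $i_\sigma$ that was not given to an earlier site in
conflict with it.

\begin{lemma}\label{lem:color}
For every site, $i_\sigma\le40\,n_\sigma/m_\sigma$.
\end{lemma}
\begin{proof}
Let $S$ consist of $\sigma$ and the earlier sites in conflict with it, so that
$i_\sigma\le|S|$. Let $\tau\in S$ have the largest scale. All the centers of $S$
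are within $cs_\tau$ of $z_\sigma$, and hence within $2cs_\tau$ of $z_\tau$. So all
the cores lie in $B(z_\tau,3cs_\tau)$. This ball has $n_\tau<2n_\sigma$ points,
since $\tau$ and $\sigma$ have the same class. Each core has at least $m_\sigma$
points, so Lemma~\ref{lem:overlap} gives $|S|\,m_\sigma\le20\cdot2n_\sigma$.
\end{proof}

We can now define the prices. The \emph{variable} of $\sigma$ is the pair
$a_\sigma=(t_\sigma,i_\sigma)$. Let $I$ be the set of these pairs, and let
$\lambda_{(t,i)}=4\ln(2i)$. By construction,
\begin{equation}\label{eq:distinct}
\sigma\ne\sigma'\ \text{ and }\ d(z_\sigma,z_{\sigma'})\le
c\max\{s_\sigma,s_{\sigma'}\}\quad\Longrightarrow\quad a_\sigma\ne a_{\sigma'} .
\end{equation}
Let $\Lambda=\min\{4+2/\e,\ 40\log_2n\}$, and set
\[ \phi_\sigma(x)=\xi_{a_\sigma}-\frac{d(x,Q_\sigma)}{s_\sigma},\qquad
\psi_s(x)=\max\Bigl\{0,\max_{\sigma:\,s_\sigma=s}\phi_\sigma(x)\Bigr\},\qquad
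g_x=\frac1\Lambda\sum_ss^\theta\psi_s(x). \]

\begin{lemma}\label{lem:lip}
This is a price system for $(M,D)$.
\end{lemma}
\begin{proof}
Property (P1) is preserved by sums with nonnegative coefficients, so it holds. For
(P2), let $u=d(x,y)>0$. The function $\psi_s$ takes values in $[0,1]$ and is
$(1/s)$-Lipschitz with respect to $d$. Hence
$|\psi_s(x)-\psi_s(y)|\le\min\{1,u/s\}$. If $\e>0$, this gives
\[ \Lambda|g_x-g_y|\le\sum_{s\le u}s^\theta+\sum_{s>u}us^{-\e}
\le\frac{u^\theta}{1-2^{-\theta}}+\frac{u^\theta}{1-2^{-\e}}
\le\Bigl(4+\frac2\e\Bigr)u^\theta . \]
For every $\e$, each scale contributes at most $u^\theta$, and it contributes only
if one of its sites reaches $x$ or $y$. By Lemma~\ref{lem:reach}, we therefore
also have $\Lambda|g_x-g_y|\le40u^\theta\log_2n$.
\end{proof}

Say that $\sigma$ \emph{owns} $x$ if $\phi_\sigma(x)=\psi_{s_\sigma}(x)>0$. An
owner of $x$ reaches $x$. By \eqref{eq:distinct}, sites of one scale that reach
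$x$ have distinct variables. So, almost surely, every $\xi_a$ lies in $(0,1)$ and
the maximum defining each $\psi_s(x)$ is attained by exactly one of its terms. We
assume this from now on. Then each point has at most one owner at each scale, and
\begin{equation}\label{eq:deriv}
\partial_ag_x=\frac1\Lambda\sum_{\substack{\sigma\text{ owns }x\\a_\sigma=a}}
s_\sigma^\theta,\qquad V(x)=\{a_\sigma:\sigma\text{ owns }x\}.
\end{equation}

\begin{lemma}\label{lem:width}
The width of the system is $O(\log n)$.
\end{lemma}
\begin{proof}
There are at most $1+\log_2n$ classes. By \eqref{eq:boundary}, each class
contributes at most $\sum_{i\ge1}(2i)^{-2}<1$ to $\sum_af_a(1)$. If a site
$\sigma$ of scale $s$ owns $x$, then Lemmas~\ref{lem:color} and~\ref{lem:reach}
give
\[ \lambda_{a_\sigma}\le4\ln(80\,n_\sigma/m_\sigma)\le4\ln(160)\,\gamma_s(x). \]
By \eqref{eq:deriv} and \eqref{eq:growth},
$\sum_{a\in V(x)}\lambda_a=O(\log n)$.
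\end{proof}

\begin{lemma}\label{lem:sep}
Let $H(x)$ be the sum of $s_\sigma^\theta$ over the owners of $x$. For all $x,y$,
\[ D(x,y)\le80\Lambda\,\Delta(x,y)+40\bigl(H(y)-H(x)\bigr). \]
\end{lemma}
\begin{proof}
Assume $x\ne y$, and let $u=d(x,y)$. Let $e(x,y)$ be the sum of $s_\sigma^\theta$
over the sites that own $x$ and do not own $y$. Then $e(y,x)=e(x,y)+H(y)-H(x)$.

Choose the scale $s$ with $10s<u\le20s$. The balls $B(x,3s)$ and $B(y,3s)$ are
disjoint, and both are contained in $B(x,23s)\cap B(y,23s)$. So the center of the
one with fewer points is light at scale $s$. That point belongs to some $Q_\sigma$
of scale $s$, and therefore has an owner of scale $s$. This owner cannot reach
both $x$ and $y$, because $u>10s$. Hence
\begin{equation}\label{eq:sep1}
\frac{D(x,y)}{20}\le s^\theta\le e(x,y)+e(y,x)=2e(x,y)+H(y)-H(x).
\end{equation}

Next let $\sigma$ own $x$ and not $y$, and suppose that $s_\sigma\ge2^{-17}u$.
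Every owner $\sigma'$ of $y$ satisfies
\[ d(z_\sigma,z_{\sigma'})\le5s_\sigma+2^{17}s_\sigma+5s_{\sigma'}
\le c\max\{s_\sigma,s_{\sigma'}\}. \]
By \eqref{eq:distinct}, $a_\sigma\notin V(y)$. By \eqref{eq:deriv}, all such sites
together contribute at most $\Lambda\Delta(x,y)$ to $e(x,y)$. The owners of $x$ of
scale less than $2^{-17}u$ contribute at most $4(2^{-17}u)^\theta\le D(x,y)/80$,
since $\theta\ge1/2$. Thus $e(x,y)\le\Lambda\Delta(x,y)+D(x,y)/80$. Substituting
this in \eqref{eq:sep1} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}.]
Apply Corollary~\ref{cor:ratio} with $\beta=80\Lambda$ and the function $40H$. By
Lemmas~\ref{lem:lip}, \ref{lem:width}, and~\ref{lem:sep}, the algorithm is
$O(\Lambda\log n)$-competitive.
\end{proof}

\section{Lower Bounds for Paths}\label{sec:lower}

In this section we prove Theorem~\ref{thm:lower}. A \emph{request} is now a set of
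allowed points. It stands for the task that costs $0$ on the set and $\infty$
elsewhere. As in~\cite{BCR23}, the adversary advances at random along two branches
of a graph, and then keeps the branch that has advanced less. We place the two
branches on the line by giving them slightly different velocities. This keeps them
apart, while the changes of velocity made at different levels are orthogonal and
cost the offline algorithm little.

Let $b$ be a large multiple of $8$, and set
\[ m=2b^2,\qquad \eta=\frac{40}b,\qquad \tau_j=(4m)^j,\qquad
C_j=\frac{(4m+b/8)^j}{b}. \]
Then $C_j/\tau_j=(1+\frac1{64b})^j/b$. Let $L$ be the first index with
$C_L>b\tau_L$, so that $L=O(b\log b)$. For $v\in\R$ write $\jb v=\sqrt{1+v^2}$ and
$v^\pm=v\pm\eta\jb v$. We have
\begin{equation}\label{eq:vel}
\jb{v^\pm}\le(1+\eta)\jb v,\qquad
\jb{v^+}^2+\jb{v^-}^2=2(1+\eta^2)\jb v^2 .
\end{equation}

\begin{definition}
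We define graphs $\Gamma_j$, each with a source and a sink. For every
\emph{velocity} $v\in\R$ we also define a map $\pi_{j,v}$ from the nodes of
$\Gamma_j$ to $\R$, which sends the source to $0$ and the sink to $v\tau_j$.

The graph $\Gamma_0$ is a path on three nodes, which $\pi_{0,v}$ maps to $0$,
$1/b$, and $v$. The graph $\Gamma_{j+1}$ has two \emph{branches} $\omega=\pm$ from
the source to the sink, each a series of $4m$ copies of $\Gamma_j$. The endpoints
of these copies are the \emph{joints} $(\omega,i)$, $0\le i\le4m$. The \emph{copy}
$(\omega,i)$ is the one that starts at the joint $(\omega,i)$. On joints we set
\[ \pi_{j+1,v}(\omega,i)=\tau_j\bigl(vi+\omega\eta\jb v\min\{i,4m-i\}\bigr). \]
On the copy $(\omega,i)$, the map $\pi_{j+1,v}$ is the matching translate of
$\pi_{j,v^\omega}$ if $i<2m$, and of $\pi_{j,v^{-\omega}}$ otherwise. Finally, for
nodes $x,y$ of $\Gamma_j$, let
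\[ \kappa_j(x,y)=\inf_{v\in\R}|\pi_{j,v}(x)-\pi_{j,v}(y)| . \]
\end{definition}

\begin{lemma}\label{lem:kappa}
The functions $\kappa_j$ have the following properties.
\begin{enumerate}
\item $|\pi_{j,v}|\le2\jb v\tau_j$. In particular, $\kappa_j\le4\tau_j$.
\item Within one copy of $\Gamma_j$ in $\Gamma_{j+1}$, we have
$\kappa_{j+1}\ge\kappa_j$.
\item If $x$ is in the copy $(+,i)$ and $y$ is in the copy $(-,i')$, where
$i,i'\le2m$, then
$\kappa_{j+1}(x,y)\ge\tau_j\bigl(\eta(i+i')-|i-i'|-6\bigr)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first claim is clear for $j=0$. If it holds for $j$, then by \eqref{eq:vel}
each copy is mapped to within $3\jb v\tau_j$ of its first joint. The joints are
mapped to within $(1+\eta)\jb v\tau_{j+1}$ of $0$. Since $b$ is large, the claim
follows for $j+1$. The second claim is immediate from the definition. For the
third, the images of the joints $(+,i)$ and $(-,i')$ are at distance at least
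$\jb v\tau_j(\eta(i+i')-|i-i'|)$. Subtract $6\jb v\tau_j$, and use $\jb v\ge1$ if
the result is positive.
\end{proof}

We next define a random request sequence $\mathcal D_j$ on $\Gamma_j$, whose last
request consists of the sink alone. The sequence $\mathcal D_0$ requests the
middle node and then the sink. The sequence $\mathcal D_{j+1}$ has three stages.
Each \emph{round} in it uses a fresh independent sample of $\mathcal D_j$.

\begin{enumerate}
\item Request the set of the two joints $(\pm,b/8)$. Then play one round for each
$i=b/8,\dots,m-1$. In this round, each request of the sample is replaced by the
union of its versions in the copies $(+,i)$ and $(-,i)$.
\item Set $i_+=i_-=m$. Repeat the following until $|i_+-i_-|=b$ or $m$ rounds of
this stage have been played. Choose a sign $\omega$ uniformly at random. Play a
round in the copy $(\omega,i_\omega)$, adding the joint $(-\omega,i_{-\omega})$ to
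every request. Increase $i_\omega$ by one.
\item Let $\omega$ be a sign with the smaller $i_\omega$. Request the joint
$(\omega,i_\omega)$, and then play one round in each remaining copy of the branch
$\omega$, in order.
\end{enumerate}
There are at most $5m$ rounds in total.

A \emph{player of level $j$} starts at the source of $\Gamma_j$ and serves
$\mathcal D_j$ online, paying $\kappa_j$ for its moves. As in~\cite{BCR23}, we give
it one more option. In response to any request it may \emph{quit}. It then pays
$2C_j$, and pays nothing afterwards.

\begin{lemma}\label{lem:online}
For $j\le L$, every player of level $j$, deterministic or randomized, has expected
cost at least $C_j$.
\end{lemma}
\begin{proof}
For $j=0$ the first request costs at least $1/b$. Assume the claim for some $j<L$,
so that $C_j\le b\tau_j$, and consider a player of level $j+1$. Charge each round
with the moves made during it. If the player quits, its fee is
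$2C_{j+1}\ge(5m+2)C_j$. Out of this fee we charge $2C_j$ to the current round, if
there is one, and $C_j$ to each later round.

Condition on the history before a round. If the player has already quit, the round
is charged $C_j$. Otherwise it stands at a joint, and we consider the three stages.

In Stage~1, a move between the branches costs at least
$\tau_j(\eta b/4-6)=4\tau_j$. By Lemma~\ref{lem:kappa}, forgetting the branch
therefore gives a player of level $j$ whose cost is at most the charge. So the
expected charge is at least $C_j$. The same holds in Stage~3, where there is only
one branch.

In Stage~2, with probability $1/2$ the round is played on the player's branch. A
move to the other branch then costs at least $\tau_j(2m\eta-b-6)\ge2C_j$, so we
may treat it as quitting at level $j$. Hence the expected charge is at least
$C_j/2$.

Let $i_\pm$ denote the final values of the counters. The three stages have
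$m-b/8$, $i_++i_--2m$, and $4m-\min\{i_+,i_-\}$ rounds. Whether a round takes
place is determined by the history before it. So the expected cost is at least
\[ C_j\,\E\Bigl[m-\frac b8+\frac{i_++i_--2m}2+4m-\min\{i_+,i_-\}\Bigr]
=C_j\Bigl(4m-\frac b8+\frac{\E|i_+-i_-|}2\Bigr). \]
A simple random walk reaches $\pm b$ in expected time $b^2$, and hence within
$m=2b^2$ steps with probability at least $1/2$. Thus $\E|i_+-i_-|\ge b/2$, and the
expected cost is at least $C_j(4m+b/8)=C_{j+1}$.
\end{proof}

\begin{lemma}\label{lem:offline}
The image under $\pi_{L,0}$ of any sample of $\mathcal D_L$ can be served on the
line, starting from $0$, at cost $O\bigl(\tau_L\sqrt{(\log b)/b}\bigr)$.
\end{lemma}
\begin{proof}
By induction on $j$, there is a simple path from the source to the sink of
$\Gamma_j$ that meets the requests of the sample in order, with waiting allowed.
It follows the branch chosen in Stage~3, and crosses the first $b/8$ copies
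arbitrarily. Such a path consists of $\tau_j$ copies of $\Gamma_0$, and
$\pi_{j,v}$ maps each of them by a translate of some $\pi_{0,u}$. On each branch,
half of the copies have velocity $v^+$ and half have velocity $v^-$. By
\eqref{eq:vel} and induction, the average of $\jb u^2$ along the path is
$(1+\eta^2)^j\jb v^2$.

For $j=L$ and $v=0$, the average of $u^2$ is therefore
$(1+\eta^2)^L-1=O((\log b)/b)$. Crossing a copy of velocity $u$ costs at most
$|u|+2/b$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}.]
The sequence $\mathcal D_L$ has at most $q=2(6m)^L$ requests. Map each node $x$ to
an integer nearest to $q\,\pi_{L,0}(x)$. The rounding changes the cost of any
solution by at most $q$. By Lemma~\ref{lem:kappa}, the image lies in an interval
of $4q\tau_L+1=\exp(O(b\log^2b))$ integers.

An online algorithm that starts at $0$ and serves the image of $\mathcal D_L$
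defines a player of level $L$, who always moves to a requested node that is mapped
to the algorithm's position. By Lemma~\ref{lem:online}, the expected cost of the
algorithm is at least $q(C_L-1)\ge q(b\tau_L-1)$. By Lemma~\ref{lem:offline}, the
offline cost is $O\bigl(q\tau_L\sqrt{(\log b)/b}\bigr)$. The last request is
$\{0\}$, so we can concatenate arbitrarily many independent samples and make the
additive constant negligible. The ratio is thus $\Omega(b^{3/2}/\sqrt{\log b})$.
Given $n$ points, we can take $b=\Theta(\log n/(\log\log n)^2)$.
\end{proof}

\section{Concluding Remarks}\label{sec:open}

Theorem~\ref{thm:main} settles where the MTS conjecture holds. It does the same
for the randomized $K$-server conjecture on subspaces of size polynomial in $K$.
For unrestricted spaces it proves one direction: if the ratio on a space is
$O(\log K)$ for all $K$, then the space is equivalent to a snowflake. We have not
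proved the converse. A natural approach is to replace the counting measure in
Section~\ref{sec:prices} by a measure that follows the servers.

Our characterization concerns a space together with all its subspaces. It does not
determine the ratio of a single finite space up to a constant factor, and
Corollary~\ref{cor:finite} is probably far from tight in $\ell$. It would also be
interesting to characterize the classes at the other extreme, where the ratio is
$\Theta(\log^2n)$.

The prices of Section~\ref{sec:prices} do not depend on $K$. This suggests a
general question. Is the ratio of the $K$-server problem on a finite metric space
always at most a constant times the ratio of MTS on the same space?

\end{document}
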